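\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cgnd}{\mathcal G_{n,d}}
\newcommand{\chnd}{\mathcal H_{n,d}}
\newcommand{\cind}{\mathcal I_{n,d}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathrm e}
\newcommand{\prob}[1]{\mathrm{Prob}\left\{#1\right\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{A First Moment Proof of Alon's Second Eigenvalue Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d\ge4$ be even, and form a $d$-regular graph from $d/2$ independent
uniform permutations of $n$ points. Friedman proved that its nontrivial
eigenvalues are at most $2\sqrt{d-1}+\epsilon$ in absolute value, outside an
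event of probability $O(n^{-\tau})$ with
$\tau=\lceil(\sqrt{d-1}+1)/2\rceil-1$. We give a short, self-contained proof,
with the optimal exponent $\lfloor(\sqrt{d-1}+1)/2\rfloor$ and the matching
lower bound. We cut a vector into a part of small support and a bounded part.
The first is controlled by counting edges in small sets, and the second by
applying Markov's and Jensen's inequalities to one Gaussian integral. No trace
of a high power and no expansion in $1/n$ is needed. The same argument handles
other models, including odd $d$.
\end{abstract}

\section{Introduction}

Let $G$ be a $d$-regular graph on $n$ vertices, with adjacency matrix $A$ and
eigenvalues $d=\lambda_1\ge\lambda_2\ge\cdots\ge\lambda_n$, and put
\[
\lambda(G)=\max_{i>1}|\lambda_i| .
\]
Alon \cite{alon} conjectured that, for fixed $d$ and $\epsilon>0$, most large
$d$-regular graphs have $\lambda_2\le2\sqrt{d-1}+\epsilon$. Friedman
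\cite{friedman} proved this, and estimated the probability of failure. Our
purpose is to give a simple proof of his theorem, including this estimate.

For even $d$, the model $\cgnd$ is defined by choosing independent uniform
permutations $\pi_1,\ldots,\pi_{d/2}$ of $\{1,\ldots,n\}$ and placing an edge
between $i$ and $\pi_\ell(i)$ for each $i$ and $\ell$. Loops and multiple edges
are kept, and a loop adds $2$ to the diagonal of $A$.

\begin{theorem}\label{th:main}
Let $d\ge4$ be even, let $\epsilon>0$, and let
$s=\lfloor(\sqrt{d-1}+1)/2\rfloor$. There are constants $c,c'>0$ such that for
all $n\ge2$ a random $G$ in $\cgnd$ satisfies
\[
\prob{\lambda(G)>2\sqrt{d-1}+\epsilon}\le \frac{c}{n^{s}},
\qquad
\prob{\lambda_2>2\sqrt{d-1}}\ge \frac{c'}{n^{s}} .
\]
\end{theorem}

This contains Theorem~1.1 of \cite{friedman}, where the first bound has the
exponent $\tau=\lceil(\sqrt{d-1}+1)/2\rceil-1\le s$. That $\tau$ can be replaced
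by $s$ was shown by Chen, Garza-Vargas, Tropp and van Handel \cite{cgtv}, as
part of their ``staircase theorem.'' Our proof gives the whole staircase with no
extra work. Throughout the paper we write
\[
q=d-1,\qquad \rho(\theta)=\frac1\theta+q\theta,\qquad
\theta_m=\min\Bigl(\frac1{\sqrt q},\frac1{2m-1}\Bigr),\qquad
\rho_m=\rho(\theta_m),
\]
for $\theta>0$ and integers $m\ge1$. Note that $\rho(\theta)\ge2\sqrt q$, with
equality only at $\theta=1/\sqrt q$. Hence $\rho_s=2\sqrt q<\rho_{s+1}$.

\begin{theorem}\label{th:stairs}
Fix an even $d\ge4$, an integer $m\ge1$, and $\epsilon>0$. In $\cgnd$:
\begin{enumerate}
\item[(a)] $\prob{\lambda(G)>\rho_m+\epsilon}=O(n^{-m})$;
\item[(b)] if $s\le m<d/2$, then
$\prob{\lambda_2>\rho_{m+1}-\epsilon}\ge n^{-m}/2$ for all large $n$.
\end{enumerate}
\end{theorem}

Since $s<d/2$, Theorem~\ref{th:main} for large $n$ is the case $m=s$. The
remaining $n\ge2$ are absorbed into $c$ and $c'$, because $\lambda_2=d$ has
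positive probability.

Two further models from \cite{friedman} are $\chnd$, in which each $\pi_\ell$ is
a uniform $n$-cycle, and $\cind$, the union of $d$ independent uniform perfect
matchings. These have no loops, and so the exponent improves.

\begin{theorem}\label{th:others}
Fix $d\ge3$ and $\epsilon>0$. Then
$\prob{\lambda(G)>2\sqrt q+\epsilon}=O(n^{-\lfloor\sqrt q\rfloor})$ in $\chnd$
($d$ even), in $\cind$ ($n$ even), and for a uniformly random simple $d$-regular
graph ($dn$ even).
\end{theorem}

Several proofs of Alon's conjecture are known. Friedman's memoir refines the
trace method of Broder and Shamir \cite{bs}, and Bordenave \cite{bordenave}
found a much shorter trace proof. Green's function methods \cite{hy,hmy} give far
more precise information, at much greater length. The simplest proof we know is
that of \cite{cgtv}. It writes expected traces as rational functions of $n$,
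bounds their expansions by the Markov brothers' inequality, extends the
coefficients to Schwartz distributions, and locates the supports of these. This
gives failure probability $O(1/n)$. To reach the exponent in
Theorem~\ref{th:main}, that paper also uses Puder's results on word measures
\cite{puder}, which rest on \cite{pp}. Parraud \cite{parraud} has recently
extended the staircase to other polynomials in random permutations, by computing
the expansion to all orders.

Our method is to bound $\ip u{Au}$ directly, for all $u$ orthogonal to the
constants with $\|u\|^2=n$. We cut $u$ at a suitable constant height and write
$u=v+w$, where $v$ is bounded, $w$ has small support, and $\ip v{Aw}$ is
negligible. Small sets in a random graph span few edges, and this bounds
$\ip w{Aw}$. The exponent $s$ comes from this step.

The main new step concerns $v$. We define a Gaussian integral $Z(G)$ whose
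expectation is at most polynomial in $n$. We then bound $\log Z(G)$ from below by
Jensen's inequality, using a Gaussian field on $G$ with mean $\alpha v$, where
$\alpha$ is small. If $v$ violated the desired bound, this mean would gain order
$\alpha^2n$. Because $v$ has average close to zero, it costs only order
$\alpha^4n$. So $Z(G)$ would be exponentially large, which is exponentially
unlikely.

The ingredients have precedents. Kahn and Szemer\'edi \cite{fks} bounded the
quadratic form by separating large and small contributions, and obtained
$O(\sqrt d)$. Lemma~\ref{lm:colour} is the first moment count behind Bowen's
$f$-invariant \cite{bowen} and behind the entropy inequalities of Backhausz and
Szegedy \cite{bsz}. The latter authors also truncate vectors and add Gaussian
noise to them, but they take the bound $2\sqrt{d-1}$ from Friedman's theorem.
Closest in spirit to Section~\ref{se:bounded} is the work of Austin
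\cite{austin}, who proves strong convergence of Haar unitary matrices from the
annealed entropy of small perturbations of the regular character. Averaged
spherical integrals were used for Wigner matrices by Guionnet and Husson
\cite{gh}, and were combined with a splitting of the eigenvector in \cite{cdg}.
The matrix $h(A)$ below is a multiple of the Bethe Hessian \cite{skz}.
Theorem~\ref{th:sparse} refines known bounds for the spectral radius of sparse
graphs \cite{hayes,dm}. The construction for the lower bound is Friedman's.

In Section~\ref{se:loops} we prove the lower bound.
Section~\ref{se:background} fixes notation and computes two integrals on the
tree. Section~\ref{se:moments} contains everything we use about random
permutations. Sections~\ref{se:sparse} and~\ref{se:bounded} treat $w$ and $v$,
and Section~\ref{se:finish} combines them. Section~\ref{se:others}, which is not
needed for Theorem~\ref{th:main}, deals with the other models. The only result
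on graphs that we quote in proving Theorem~\ref{th:main} is Kesten's theorem that
the $d$-regular tree has norm $2\sqrt q$.

Constants in $O(\cdot)$ may depend on $d$ and on the other fixed parameters, but
never on $n$, on the graph, or on a vector. We write $\|x\|$ for the Euclidean
norm of $x\in\R^n$, and $\bar x=n^{-1}\sum_ix_i$ for its average.

\section{The Effect of Loops}\label{se:loops}

We begin with the event that limits the exponent.

\begin{proof}[Proof of Theorem~\ref{th:stairs}(b)]
By inclusion/exclusion, some vertex $o$ is fixed by all of
$\pi_1,\ldots,\pi_{m+1}$ with probability at least
\[
n\cdot n^{-m-1}-\binom n2\bigl(n(n-1)\bigr)^{-m-1}\ge n^{-m}/2 .
\]
Suppose this happens. Let $\theta=1/(2m+1)$. Since $m\ge s$, we have
$q\theta^2<1$ and $\theta=\theta_{m+1}$. Put $g_i=\theta^{\dist(o,i)}$, with
$g_i=0$ off the component of $o$. Then $Ag\ge\rho(\theta)g$ entrywise. Indeed, at
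$o$ we have
\[
(Ag)_o\ge2(m+1)+(d-2m-2)\theta=\rho(\theta).
\]
Any other vertex $i$ of the component has an edge to a vertex of value
$g_i/\theta$, and its other $q$ edges lead to values at least $\theta g_i$.
Splitting $g$ into its constant part and the rest, we get
\[
\rho(\theta)\|g\|^2\le\ip g{Ag}\le\lambda_2\|g\|^2+2dn\bar g^2 .
\]
As $\|g\|\ge1$, it remains to see that $\sqrt n\,\bar g\to0$ uniformly in $G$.
For any $R$, Cauchy--Schwarz outside the ball of radius $R$ about $o$ gives
\[
\sqrt n\,\bar g\le\frac{d^{R+1}}{\sqrt n}
+\Bigl(\sum_{k>R}dq^{k-1}\theta^{2k}\Bigr)^{1/2}.
\]
Let $n\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Background and Terminology}\label{se:background}

\subsection{Graphs and a Quadratic Form}

Let $E$ be the multiset of the $dn/2$ edges of $G$. For a set $S$ of vertices,
$e(S)$ is the number of edges, including loops, with both ends in $S$. For a real
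parameter $\theta$ with $|\theta|<1$, define the symmetric function
\begin{equation}\label{eq:phi}
\phi(a,b)=2\theta ab-\theta^2(a^2+b^2)=(1-\theta^2)b^2-(b-\theta a)^2 .
\end{equation}
Since $G$ is $d$-regular,
\begin{equation}\label{eq:sumphi}
\sum_{ij\in E}\phi(x_i,x_j)=\theta\ip x{Ax}-d\theta^2\|x\|^2 .
\end{equation}

\subsection{The Tree}

Let $A_T$ be the adjacency operator of the infinite $d$-regular tree, and let
$\mu$ be its spectral measure at a vertex $o$. Kesten \cite{kesten} showed that
$\|A_T\|=2\sqrt q$, so the probability measure $\mu$ is supported in
$I=[-2\sqrt q,2\sqrt q]$.

A vertex $i$ of $G$ is \emph{$R$-treelike} if the subgraph induced on the ball of
radius $R$ about $i$ is a tree; loops and double edges count as cycles. For a
polynomial $p$ of degree at most $R$, counting walks shows that
\begin{equation}\label{eq:local}
\begin{aligned}
p(A)_{ii}&=\textstyle\int p\,d\mu&&\text{if $i$ is $R$-treelike},\\
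p(A)_{ij}&=0&&\text{if $\dist(i,j)>R$}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lm:tree}
Let $|\theta|<1/\sqrt q$ and
\[
h(t)=\frac{1+q\theta^2-\theta t}{1-\theta^2}.
\]
Then $h>0$ on $I$, and
\[
\int\frac{d\mu}{h}=1,\qquad \int\log h\,d\mu=-\frac d2\log(1-\theta^2).
\]
\end{lemma}

\begin{proof}
The numerator $k=1+q\theta^2-\theta t$ is at least $(1-|\theta|\sqrt q)^2>0$ on
$I$. The function $g(i)=\theta^{\dist(o,i)}$ on the tree is square summable, and
$h(A_T)g$ equals $1$ at $o$ and $0$ elsewhere. Hence $\int h^{-1}d\mu=g(o)=1$.
Next, $\theta\,\partial k/\partial\theta=k-(1-q\theta^2)$, so
\[
\theta\frac{d}{d\theta}\int\log k\,d\mu
=1-\frac{1-q\theta^2}{1-\theta^2}=\frac{(d-2)\theta^2}{1-\theta^2}.
\]
Since $k=1$ at $\theta=0$, we get
$\int\log k\,d\mu=-\frac{d-2}2\log(1-\theta^2)$. Now subtract
$\log(1-\theta^2)$.
\end{proof}

\section{Two First Moment Estimates}\label{se:moments}

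The upper bound uses the distribution of $G$ only through
Lemmas~\ref{lm:count} and~\ref{lm:colour}.

\subsection{Small Sets}

\begin{lemma}\label{lm:count}
Let $C=3^d\ee$. For integers $1\le k\le n/4$ and $j\ge0$, the expected number of
sets $S$ with $|S|=k$ and $e(S)\ge k+j$ is at most $C^k(k/n)^j$.
\end{lemma}

\begin{proof}
Fix $S$, and reveal the values $\pi_\ell(i)$ for $i\in S$ one at a time. This
takes at most $dk$ steps. Given the past, each value is uniform over at least
$n/2$ vertices, so it lies in $S$ with probability at most $2k/n$. Therefore
\[
\prob{e(S)\ge k+j}\le\binom{dk}{k+j}\Bigl(\frac{2k}n\Bigr)^{k+j}
\le3^{dk}\Bigl(\frac kn\Bigr)^{k+j}.
\]
There are at most $(\ee n/k)^k$ choices of $S$.
\end{proof}

\begin{lemma}\label{lm:small}
Fix an integer $m\ge1$.
\begin{enumerate}
\item[(a)] For each $\eta>0$ there is a $\delta\in(0,1/4]$ such that, with
probability $1-O(n^{-m})$, every $S$ with $|S|\le\delta n$ satisfies
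\begin{equation}\label{eq:sparse}
e(S)\le(1+\eta)|S|+m-1 .
\end{equation}
\item[(b)] For each $R$, with probability $1-O(n^{-m})$ all but at most
$\sqrt n$ vertices are $R$-treelike.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $\delta\le1/4$ with $C\delta^\eta\le1/2$. A set of size $k$ that
violates \eqref{eq:sparse} has $k\ge1$ and $e(S)\ge k+m+\lfloor\eta k\rfloor$.
The expected number of such sets with $k\le\delta n$ is at most
\[
\sum_{1\le k\le\delta n}C^k\Bigl(\frac kn\Bigr)^{m}\delta^{\eta k-1}
\le\frac{1}{\delta n^{m}}\sum_{k\ge1}k^m2^{-k}=O(n^{-m}).
\]

(b) Let $B$ be the number of vertices that are not $R$-treelike. Given a
$2m$-tuple of such vertices, let $S$ be the union of their balls of radius $R$.
Then $|S|\le D=2md^{R+1}$. Each component induced on $S$ contains a cycle, so
$e(S)\ge|S|$. A given $S$ arises from at most $D^{2m}$ tuples, and so
Lemma~\ref{lm:count} with $j=0$ gives $\E B^{2m}=O(1)$. Markov's inequality now
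gives $\prob{B>\sqrt n}=O(n^{-m})$.
\end{proof}

\subsection{Colourings}

A \emph{step function with $N$ colours} is a symmetric function
$\Psi\colon\R^2\to(0,\infty)$ for which $\R$ can be partitioned into $N$ Borel
sets, the colours, so that $\Psi(a,b)$ depends only on the colours of $a$ and
$b$. For $x\in\R^n$ let
\[
M(x)=\frac1{n^2}\sum_{i,j=1}^n\Psi(x_i,x_j).
\]

\begin{lemma}\label{lm:colour}
For each $d$ and $N$ there is a $C'$ such that, for every step function $\Psi$
with $N$ colours, every $n\ge2$, and every fixed $x\in\R^n$,
\[
\E\prod_{ij\in E}\Psi(x_i,x_j)\le n^{C'}M(x)^{dn/2}.
\]
\end{lemma}

\begin{proof}
By independence it suffices to treat one uniform permutation $\pi$. Give vertex
$i$ the colour of $x_i$, and let $n_1,n_2,\ldots$ be the sizes of the nonempty
colour classes. Let $\sigma(1),\ldots,\sigma(n)$ be independent uniform vertices.
The event that each class $c$ is hit exactly $n_c$ times has probability
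\[
\frac{n!}{n^n}\prod_c\frac{n_c^{\,n_c}}{n_c!}\ge(\ee\sqrt n)^{-N},
\]
since $(k/\ee)^k\le k!\le\ee\sqrt k\,(k/\ee)^k$ for $k\ge1$. Conditioned on this
event, the sequence of colours of $\sigma(1),\ldots,\sigma(n)$ has the same law
as that of $\pi(1),\ldots,\pi(n)$. Hence
\[
(\ee\sqrt n)^{-N}\,\E\prod_i\Psi(x_i,x_{\pi(i)})
\le\E\prod_i\Psi(x_i,x_{\sigma(i)})
=\prod_i\Bigl(\frac1n\sum_j\Psi(x_i,x_j)\Bigr).
\]
By the inequality of arithmetic and geometric means, the last product is at most
$M(x)^n$.
\end{proof}

\section{Vectors of Small Support}\label{se:sparse}

The next theorem is deterministic. Its condition on $\theta$ is what produces the
exponent $s$.

\begin{theorem}\label{th:sparse}
Let $G$ be $d$-regular, and let $w$ be a vector such that every subset $S$ of its
support satisfies \eqref{eq:sparse}. If $0<\theta<1$ and $(2m-1)\theta\le1$, then
\[
|\ip w{Aw}|\le\bigl(\rho(\theta)+\eta/\theta\bigr)\|w\|^2 .
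\]
\end{theorem}

\begin{proof}
Taking absolute values and rescaling, we may assume that $w\ge0$ and
$\max_iw_i=1$. For $0\le b\le1$ let
\[
F(b)=(1-\theta^2)b^2-(b-\theta)_+^2,
\]
where $z_+=\max(z,0)$. Then $F(0)=0$ and $F(1)=2\theta(1-\theta)$. Also $F$ is
increasing, since $F'(b)=2\theta(1-\theta b)$ for $b\ge\theta$. By
\eqref{eq:phi}, we have $\phi(a,b)\le F(b)$ for all $a,b\in[0,1]$. We use this on
each edge, with $b$ the smaller of the two values. Writing $S_t=\{i:w_i>t\}$ and
applying \eqref{eq:sparse} to $S_t$, we get
\begin{align}
\sum_{ij\in E}\phi(w_i,w_j)
&\le\sum_{ij\in E}F\bigl(\min(w_i,w_j)\bigr)=\int_0^1F'(t)\,e(S_t)\,dt
\label{eq:levels}\\
&\le(1+\eta)\sum_iF(w_i)+(m-1)F(1).\notag
\end{align}
Now $F(b)\le(1-\theta^2)b^2$, and one of the $w_i$ equals $1$. So the last line
is at most
\[
\eta\|w\|^2+(1-\theta^2)\bigl(\|w\|^2-1\bigr)+mF(1).
\]
The hypothesis $2m\theta\le1+\theta$ says exactly that $mF(1)\le1-\theta^2$.
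Together with \eqref{eq:sumphi}, this gives
\[
\theta\ip w{Aw}\le(d\theta^2+1-\theta^2+\eta)\|w\|^2
=(1+q\theta^2+\eta)\|w\|^2 .\qedhere
\]
\end{proof}

\section{Bounded Vectors}\label{se:bounded}

\begin{theorem}\label{th:bounded}
Fix $m\ge1$ and $\epsilon>0$. With probability $1-O(n^{-m})$, every
$v\in[-1,1]^n$ satisfies
\[
|\ip v{Av}|\le2\sqrt q\,\|v\|^2+dn\bar v^2+\epsilon n .
\]
\end{theorem}

We first reduce this to the following lemma, in which $h$ is as in
Lemma~\ref{lm:tree}.

\begin{lemma}\label{lm:key}
Fix $m\ge1$, $0<|\theta|<1/\sqrt q$, and $0<\alpha\le1$. With probability
$1-O(n^{-m})$, every $y\in[-\alpha,\alpha]^n$ satisfies
\[
-\ip y{h(A)y}\le d|\theta|\,n\bar y^2+5(d+1)\alpha^4n .
\]
\end{lemma}

Indeed, take $y=\alpha v$, and multiply the inequality by
$(1-\theta^2)/(|\theta|\alpha^2)$. The result is
\[
\operatorname{sign}(\theta)\,\ip v{Av}
\le\rho(|\theta|)\|v\|^2+dn\bar v^2+\frac{5(d+1)\alpha^2}{|\theta|}\,n .
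\]
Choose $|\theta|$ with $\rho(|\theta|)\le2\sqrt q+\epsilon/2$, and then $\alpha$
so small that the last term is at most $\epsilon n/2$. Since $\|v\|^2\le n$, the
two signs of $\theta$ give Theorem~\ref{th:bounded}.

The rest of this section proves Lemma~\ref{lm:key}. Put $\kappa=\alpha^4$.

\subsection{The Gaussian Kernel}

Let $(Y,Y')$ be a pair of standard normal variables with correlation $\theta$.
Its density, relative to the law of an independent pair, is Mehler's kernel
\[
\psi(a,b)=\frac1{\sqrt{1-\theta^2}}
\exp\Bigl(\frac{\phi(a,b)}{2(1-\theta^2)}\Bigr).
\]
We need two identities. First, by \eqref{eq:sumphi},
\begin{equation}\label{eq:sumpsi}
\sum_{ij\in E}\log\psi(x_i,x_j)
=\frac12\|x\|^2-\frac12\ip x{h(A)x}-\frac{dn}4\log(1-\theta^2).
\end{equation}
Second, let $U,U'$ be independent normal variables with variance $1$ and means
$a,b$. Shifting a standard normal by $a$ multiplies its density at $t$ by
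$\ee^{at-a^2/2}$, and so
\begin{equation}\label{eq:mehler}
\E\,\psi(U,U')=\E\,\ee^{aY+bY'-(a^2+b^2)/2}=\ee^{\theta ab}.
\end{equation}

\subsection{Two Approximations}

We would like to use a Gaussian field with covariance $h(A)^{-1}$, and to apply
Lemma~\ref{lm:colour} to $\psi$. But $h(A)$ need not be positive definite, and
$\psi$ is not a step function. So we approximate both. The choices below depend
only on $d,\theta,\alpha$.

For a continuous function $f>0$ on $[-d,d]$, set
\[
\beta=\log f-hf+1-\frac d2\log(1-\theta^2).
\]
If $f=1/h$ on $I$, then Lemma~\ref{lm:tree} gives $\int f\,d\mu=1$ and
$\int\beta\,d\mu=0$. Extend $1/h$ from $I$ to a positive continuous function on
$[-d,d]$, approximate it uniformly by a polynomial, and normalize. This gives a
\emph{polynomial} $f$, positive on $[-d,d]$, with
\[
\int f\,d\mu=1,\qquad\int\beta\,d\mu\ge-\kappa .
\]
Fix this $f$ and its $\beta$. Fix also a polynomial $p$ with $p\le\beta$ on
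$[-d,d]$ and $\int p\,d\mu\ge-2\kappa$, and an integer $R\ge1$ that bounds the
degrees of $f$ and $p$.

Call a pair $(U,U')$ of random variables \emph{admissible} if each is normal,
with mean in $[-1,1]$ and variance at most $\max_{[-d,d]}f$. The two may be
dependent, or equal. Since $\log\psi$ is a quadratic polynomial, Cauchy--Schwarz
shows that for a large enough $L$ every admissible pair satisfies
\[
\E\Bigl[\bigl(1+|\log\psi(U,U')|\bigr)\,
\mathbf 1\{(U,U')\notin[-L,L]^2\}\Bigr]\le\kappa .
\]
Partition $[-L,L]$ into finitely many intervals. On each product of two of them
let $\Psi$ be the supremum of $\psi$, and off $[-L,L]^2$ let $\Psi=1$. Take the
intervals so short that $\psi\le\Psi\le\psi+\kappa$ on $[-L,L]^2$. Then $\Psi$ is
a step function, and every admissible pair satisfies
\begin{equation}\label{eq:step}
\begin{aligned}
\E\log\Psi(U,U')&\ge\E\log\psi(U,U')-\kappa,\\
\E\,\Psi(U,U')&\le\E\,\psi(U,U')+2\kappa .
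\end{aligned}
\end{equation}

\subsection{The Integral}

Let $\gamma$ be the standard Gaussian measure on $\R^n$, and define
\[
Z(G)=\int M(x)^{-dn/2}\prod_{ij\in E}\Psi(x_i,x_j)\;d\gamma(x).
\]
The function $M$ does not depend on $G$, so Lemma~\ref{lm:colour} gives
$\E Z\le n^{C'}$. By Markov's inequality and Lemma~\ref{lm:small}(b), with
probability $1-O(n^{-m})$ we have
\begin{equation}\label{eq:good}
\log Z(G)\le\kappa n,\quad\text{and all but at most $\sqrt n$ vertices are
$R$-treelike.}
\end{equation}
We show that, for large $n$, every graph satisfying \eqref{eq:good} satisfies the
conclusion of Lemma~\ref{lm:key}.

Fix such a graph and any $y\in[-\alpha,\alpha]^n$. From here to the end of the
section, expectations are taken only over a vector $\xi$ of law $\gamma$. The
matrix $f(A)$ is positive definite, so we may set
\[
X=y+f(A)^{1/2}\xi .
\]
This Gaussian vector has mean $y$ and covariance $f(A)$, and every pair
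$(X_i,X_j)$ is admissible. Its density $Q$ relative to $\gamma$ is positive, and
\begin{equation}\label{eq:density}
\log Q(X)=\frac12\|X\|^2-\frac12\|\xi\|^2-\frac12\Tr\log f(A).
\end{equation}
Write $Z(G)$ as the expectation of its integrand at $X$, divided by $Q(X)$.
Jensen's inequality, followed by $\E\log M(X)\le\log\E M(X)$, gives
\begin{equation}\label{eq:jensen}
\log Z(G)\ge\E\Bigl[\sum_{ij\in E}\log\Psi(X_i,X_j)-\log Q(X)\Bigr]
-\frac{dn}2\log\E M(X).
\end{equation}

Consider the first term. We have $\E\|\xi\|^2=n$ and
\[
\E\ip X{h(A)X}=\ip y{h(A)y}+\Tr\bigl(h(A)f(A)\bigr).
\]
So \eqref{eq:sumpsi} and \eqref{eq:density} give the exact formula
\[
\E\Bigl[\sum_{ij\in E}\log\psi(X_i,X_j)-\log Q(X)\Bigr]
=-\frac12\ip y{h(A)y}+\frac12\Tr\beta(A).
\]
By \eqref{eq:local} and \eqref{eq:good}, for large $n$,
\[
\Tr\beta(A)\ge\Tr p(A)\ge-2\kappa n-O(\sqrt n)\ge-3\kappa n .
\]
By \eqref{eq:step}, replacing $\psi$ with $\Psi$ loses at most $\kappa$ per edge.
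Hence the first term of \eqref{eq:jensen} is at least
\begin{equation}\label{eq:first}
-\frac12\ip y{h(A)y}-\frac{d+3}2\,\kappa n .
\end{equation}

Now consider the second term. For all but $O(n^{3/2})$ of the $n^2$ pairs
$(i,j)$, both vertices are $R$-treelike and $\dist(i,j)>R$. For such a pair,
\eqref{eq:local} shows that $X_i$ and $X_j$ are independent with variance $1$.
Then \eqref{eq:step} and \eqref{eq:mehler} give
$\E\,\Psi(X_i,X_j)\le\ee^{\theta y_iy_j}+2\kappa$. Since $\Psi$ is bounded, the
other pairs contribute $O(n^{-1/2})$ to $\E M(X)$. Finally,
$\ee^z\le1+z+z^2$ for $|z|\le1$, and $(\theta y_iy_j)^2\le\alpha^4=\kappa$. Thus
for large $n$,
\begin{equation}\label{eq:second}
\E M(X)\le\frac1{n^2}\sum_{i,j}\ee^{\theta y_iy_j}+3\kappa
\le1+\theta\bar y^2+4\kappa .
\end{equation}

Substituting \eqref{eq:good}, \eqref{eq:first} and \eqref{eq:second} into
\eqref{eq:jensen}, and using $\log(1+z)\le z$, we obtain
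\[
\kappa n\ge-\frac12\ip y{h(A)y}-\frac{d+3}2\,\kappa n
-\frac{dn}2\bigl(|\theta|\bar y^2+4\kappa\bigr).
\]
This is the inequality of Lemma~\ref{lm:key}. \qed

\section{Finishing the Proof for $\cgnd$}\label{se:finish}

We now prove Theorem~\ref{th:stairs}(a). Fix $\eta\in(0,1)$, take $\delta$ from
Lemma~\ref{lm:small}(a), and set
\[
K_0=\delta^{-1/2},\qquad K_1=K_0\,\ee^{1/\eta}.
\]
Apply Theorem~\ref{th:sparse} with $\theta=\theta_m$, and apply
Theorem~\ref{th:bounded} to $v/K_1$ with $\epsilon=\eta/K_1^2$. Recalling that
$\rho_m\ge2\sqrt q$, we see that with probability $1-O(n^{-m})$,
\begin{align}
|\ip w{Aw}|&\le(\rho_m+\eta/\theta_m)\|w\|^2
&&\text{if $|\operatorname{supp}w|\le\delta n$},\label{eq:w}\\
|\ip v{Av}|&\le\rho_m\|v\|^2+dn\bar v^2+\eta n
&&\text{if $\|v\|_\infty\le K_1$}.\label{eq:v}
\end{align}
Assume that both hold, and let $u$ be any vector with $\bar u=0$ and
$\|u\|^2=n$.

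For $K>0$ let $H(K)=\sum_i(|u_i|-K)_+$. Then $\int_0^\infty H(K)\,dK=n/2$,
whereas $\int_{K_0}^{K_1}(\eta n/K)\,dK=n$. So there is a $K\in[K_0,K_1]$ with
\[
K\,H(K)\le\eta n .
\]
Let $v_i$ be the point of $[-K,K]$ nearest to $u_i$, and let $w=u-v$, so that
$\|w\|_1=H(K)$. We have the following.
\begin{enumerate}
\item $\|v\|_\infty\le K_1$ and $|\operatorname{supp}w|\le n/K^2\le\delta n$.
\item $\|v\|^2+\|w\|^2\le n$, because $v_iw_i\ge0$.
\item $|\bar v|=|\bar w|\le\|w\|_1/n\le\eta$, because $\bar u=0$ and $K\ge1$.
\item $|\ip v{Aw}|\le\|Av\|_\infty\|w\|_1\le dK\,H(K)\le d\eta n$.
\end{enumerate}
Adding \eqref{eq:w}, \eqref{eq:v} and the two cross terms gives
\[
|\ip u{Au}|\le\Bigl(\rho_m+\bigl(3d+1+1/\theta_m\bigr)\eta\Bigr)n .
\]
The eigenvalues of $A$ on the vectors of average zero are
$\lambda_2,\ldots,\lambda_n$. Hence
$\lambda(G)\le\rho_m+(3d+1+1/\theta_m)\eta$, and we choose $\eta$ small in terms
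of $\epsilon$. This completes the proofs of Theorems~\ref{th:stairs}
and~\ref{th:main}. \qed

\section{Finishing the Proofs for the Other Models}\label{se:others}

To prove Theorem~\ref{th:others} we need two things: a sharper form of
Theorem~\ref{th:sparse} for graphs without loops, and Lemmas~\ref{lm:count}
and~\ref{lm:colour} in each model. Nothing else in the upper bound used the model
or the parity of $d$.

\begin{lemma}\label{lm:loopless}
If $G$ has no loops, then Theorem~\ref{th:sparse} holds with the condition
$(2m-1)\theta\le1$ weakened to $m\theta\le1$.
\end{lemma}

\begin{proof}
Normalize $w$ as before, and let $1\ge b$ be its two largest entries. With no
loops, $e(S_t)=0$ for $t\ge b$. So the integral in \eqref{eq:levels} is at most
\begin{multline*}
(1+\eta)\sum_iF\bigl(\min(w_i,b)\bigr)+(m-1)F(b)\\
\le\eta\|w\|^2+(1-\theta^2)\bigl(\|w\|^2-1-b^2\bigr)+(m+1)F(b).
\end{multline*}
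With $a=\min(1,b/\theta)$ we have
$F(b)=\phi(a,b)\le\theta(1-\theta)(1+b^2)$, since $2ab\le a^2+b^2\le1+b^2$. As
$(m+1)\theta\le1+\theta$, it follows that
$(m+1)F(b)\le(1-\theta^2)(1+b^2)$. We finish as before.
\end{proof}

In $\chnd$, when we reveal $\pi_\ell(i)$, it is uniform over the unused values
other than the one that would close a cycle. There are at least $n-k$ of these,
so the proof of Lemma~\ref{lm:count} applies. A uniform permutation is an
$n$-cycle with probability $1/n$, so Lemma~\ref{lm:colour} holds with $C'$
increased by $d/2$.

In $\cind$, reveal the edges meeting $S$ one at a time. There are at most $dk$
steps, and each new partner is uniform over at least $n-2k\ge n/2$ vertices. This
gives Lemma~\ref{lm:count}. For Lemma~\ref{lm:colour}, write a uniform matching
as the pairs $\{\pi(2i-1),\pi(2i)\}$ for a uniform permutation $\pi$, and replace
$\pi$ by $\sigma$ as before. The resulting expectation is exactly $M(x)^{n/2}$
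for each of the $d$ matchings.

In the configuration model each vertex carries $d$ points, and the edges come
from one uniform matching of all $dn$ points. The two arguments for $\cind$
apply to these points. A revealed partner belongs to a vertex of $S$ with
probability at most $dk/(dn-2dk)\le2k/n$, and the expectation with $\sigma$ is
$M(x)^{dn/2}$. For fixed $d$ and large $n$, this graph is simple with probability
bounded away from zero, and it is then uniform among simple $d$-regular graphs
\cite{bollobas}. So conditioning on simplicity changes the probabilities of the
bad events by at most a constant factor.

In each case we now repeat Section~\ref{se:finish}, using
Lemma~\ref{lm:loopless} with $m=\lfloor\sqrt q\rfloor$, and with $1/\sqrt q$ and
$2\sqrt q$ in place of $\theta_m$ and $\rho_m$. This proves
Theorem~\ref{th:others}. \qed

\section{Closing Remarks}

\paragraph{Tangles.}
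In the trace method, small subgraphs with many cycles (the tangles of
\cite{friedman}) spoil the moments and have to be removed from the count. Here
they never have to be identified. They affect only $w$, through the term $m-1$ in
\eqref{eq:sparse}. The estimate for $v$ holds outside an event whose probability
is smaller than any power of $1/n$.

\paragraph{The trivial eigenvalue.}
The eigenvalue $d$ needs no separate treatment, and no expansion property of
large sets is used. It appears only as the term $\theta\bar y^2$ in
\eqref{eq:second}. When $\bar y=0$, the first nonconstant term in the average of
$\ee^{\theta y_iy_j}$ has degree four in $y$, while $\ip y{h(A)y}$ has degree
two. This difference in degree is what makes the constant sharp.

\paragraph{What is not proved.}
We keep $\epsilon$ fixed, as in Friedman's theorem. The methods of
\cite{cgtv,hy,hmy} allow $\epsilon$ to be a negative power of $n$, and those of
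\cite{cgtv,parraud} apply to other polynomials in random permutations. We make no
such claims here. For the models other than $\cgnd$ we have proved only upper
bounds, and we have not treated the model with half-loops in \cite{friedman}.

\end{document}
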